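\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\Cap}{{\rm cap}}
\newcommand{\Ent}{{\rm Ent}}

\begin{document}

\title[Asymmetric zero range processes in the thermodynamic limit]
{The evolution of the condensate of asymmetric zero range processes in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place $N$ particles on the torus $\bb Z/L\bb Z$, and let a site with $k$ particles send one of them to its right neighbor at rate $g(k)$, where $g(1)=1$ and $g(k)=[k/(k-1)]^\alpha$ for $k\ge2$. Suppose that $\alpha>2$ and that $N/L$ tends to a supercritical density. We prove that, from any initial configuration, the process relaxes within time $L^{2+o(1)}$ to a mixture of stationary states conditioned on the position of the condensate. On the time scale $L^\alpha$ the condensate then jumps, at Poisson times of explicit rate, to uniformly distributed points of the circle. For a class of non-reversible walks which contains the finite range walks with a drift in every dimension, we also obtain sharp capacity estimates and the stationary motion of the condensate, for all $\alpha>1$ and on lattices which may grow with $N$.
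\end{abstract}

\maketitle

\section{Introduction}

In a sticky zero range process, a macroscopic number of particles stay on one site for a long time and then move together to another one. On a fixed finite set this motion is well understood. Beltr\'an and Landim \cite{bl} proved, for reversible dynamics and $\alpha>1$, that on the time scale $N^{1+\alpha}$ the condensate performs a random walk with rates proportional to the capacities of the underlying walk. Landim \cite{l} treated the totally asymmetric process on a fixed torus for $\alpha>3$, and Seo \cite{s} general non-reversible walks for $\alpha>2$. Other approaches, the symmetric case with $\alpha=1$ and a model with two species can be found in \cite{or,lms1,lms2,kl}.

Much less is known in the thermodynamic limit, where the number $L$ of sites is proportional to $N$. Armend\'ariz, Grosskinsky and Loulakis \cite{agl} obtained a L\'evy limit on the time scale $L^{1+\alpha}$ for the symmetric process on the ring with $\alpha>20$. For the totally asymmetric process, Godr\`eche and Luck \cite{gol} predicted from a Markovian ansatz and from simulations that, for all $\alpha>2$, the time scale is $L^\alpha$ and the jumps are spread over the whole ring. The arguments of \cite{l,s} do not reach this regime. They compare the dynamics with its symmetric part through a sector condition, whose constant diverges with $L$, and they need the process to visit every configuration of a well before leaving it.

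In this article we prove this prediction for the model of \cite{l}, for all $\alpha>2$, all supercritical densities and all initial configurations. As far as we know, no earlier result describes the motion of the condensate of a non-reversible zero range process in the thermodynamic limit.

The proof rests on the observation that a sector inequality with a constant independent of $L$ survives if one of the two functions is measured by its variation when a particle is added. We use it twice. First, we build a test function on which the generator acts as the generator of the condensate, up to an error which is small in this sense. This gives the capacities and the stationary motion without any mixing estimate. Second, we regard a large cluster as a source of particles and estimate a weighted entropy of the first $y$ sites to its right. This shows that the process seen from the condensate thermalizes within time $N^{2+o(1)}$.

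Several ingredients are borrowed. The change of variables \eqref{form}, the profile $W$ of Section \ref{test} and the use of harmonic functions of the underlying walk come from \cite{bl,l,s}. Deriving metastability from approximate solutions of an equation for the generator is in the spirit of \cite{or,lms2,kl}. Lemma \ref{coarse} contains a one block estimate as in \cite{gpv}, and entropy balances for nested marginals go back at least to \cite{hs}.

\smallskip\noindent{\bf Condensation.} For $\alpha>2$ the stationary product measures have a maximal density $\rho_c<\infty$. Above this density, the excess of particles gathers on a single site \cite{jmp,gss,al}. For $\alpha\le2$ there is no condensation at finite density, so that the range $\alpha>2$ cannot be enlarged in the thermodynamic limit.

\section{Notation and results}

Fix $\alpha>1$. Let $a(0)=1$, $g(0)=0$ and, for $n\ge1$, $a(n)=n^\alpha$, $g(n)=a(n)/a(n-1)$. Set
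\[
\Gamma=\sum_{n\ge0}\frac1{a(n)}\;,\qquad \nu(n)=\frac1{\Gamma a(n)}\;,\qquad I=\int_0^1u^\alpha(1-u)^\alpha\,du\;.
\]
Let $V$ be a finite abelian group with $L\ge2$ elements, and let $p(x,y)=p(y-x)$ be an irreducible transition probability on $V$ with $p(0)=0$. Both may depend on $N$. The zero range process $\eta(t)$ on $E_N=\{\eta\in\bb N^V:\sum_x\eta_x=N\}$ has generator
\[
(\mc LF)(\eta)=\sum_{x,y\in V}g(\eta_x)\,p(x,y)\,\{F(\eta-\mf d_x+\mf d_y)-F(\eta)\}\;,
\]
where $\mf d_x$ is the configuration with one particle, at $x$. Its law is denoted by $\mb P_\eta$ and its semigroup by $\mc P_t$. The \emph{totally asymmetric} process corresponds to $V=\bb Z/L\bb Z$ and $p(1)=1$. Limits are taken as $N\to\infty$, and constants $c$, $C$ depend neither on $N$ nor on $L$.

\smallskip\noindent{\bf Stationary states.} We write $\nu$ also for products of $\nu$. Let $\zeta_1,\zeta_2,\dots$ be independent with law $\nu$, and $S_k=\zeta_1+\dots+\zeta_k$. The stationary state is
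\[
\mu(\eta)=\nu(\eta)/Z\;,\qquad Z=P[S_L=N]\;.
\]
Let $\<\cdot,\cdot\>$ be the scalar product of $L^2(\mu)$, $\mc L^*$ the adjoint of $\mc L$, and $D(h)=\<h,-\mc Lh\>$.

Put $\rho=\rho_c=\sum_nn\nu(n)$ if $\alpha>2$, and $\rho=\sum_{n\le L}n\nu(n)$ if $\alpha\le2$. The excess mass is $M=N-\rho L$. We assume that $M>0$ and that
\begin{equation}\tag{A}
\beta_N:=LM^{1-\alpha}\to0\;,\qquad \frac{L\log(1/\beta_N)}{M^2}\sum_{n\le M}n^2\nu(n)\to0\;.
\end{equation}
This means $M\gg L^{1/(\alpha-1)}$ if $\alpha<3$, and $M\gg\sqrt{L\log L}$ if $\alpha>3$. It holds if $L$ is fixed. It also holds if $\alpha>2$ and $\liminf N/L>\rho_c$.

\smallskip\noindent{\bf Capacities.} For disjoint sets $\ms A,\ms B\subset E_N$, the capacity $\Cap_N(\ms A,\ms B)$ is the stationary rate of the jumps which start from a configuration of $\ms A$ and after which the process reaches $\ms B$ before $\ms A$. We recall from \cite{gal} that it is symmetric in $\ms A$, $\ms B$, and that it is the same for $\mc L$ and $\mc L^*$.

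For the underlying walk, $\Cap(x,y)=q(x,y)/L$, where $q(x,y)=q(y,x)$ is the probability that the walk started at $x$ visits $y$ before returning to $x$. We assume that
\begin{equation}\tag{B}
q(x,y)\ge q_0>0\quad\text{for all $x\ne y$ and all $N$.}
\end{equation}
In the totally asymmetric case $q\equiv1$. Condition (B) also holds for any fixed walk, on complete graphs, and for finite range walks on $d$-dimensional tori if they have a drift or if $d\ge3$ (Lemma \ref{walks}).

\smallskip\noindent{\bf Tunneling.} For a sequence $\ell_N\ll M$, define the wells
\[
\ms E^x=\{\eta\in E_N:\ |\eta_x-M|\le\ell_N\,,\ \eta_y\le\ell_N\text{ for all }y\ne x\}\;.
\]
Let $\ms E(A)=\bigcup_{x\in A}\ms E^x$, $\ms E=\ms E(V)$, $\Delta=E_N\setminus\ms E$ and $\mu^x=\mu(\,\cdot\,|\,\ms E^x)$. We fix any sequence $\ell_N\ll M$ such that $\mu(\Delta)\to0$. Such sequences exist, as shown in Section \ref{static}.

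\begin{theorem}\label{mt1}
Let $\alpha>1$. Assume {\rm(A)}, {\rm(B)} and $N=O(M)$. Then, uniformly over the nonempty proper subsets $A$ of $V$,
\[
\Cap_N\big(\ms E(A),\ms E(A^c)\big)=\frac{1+o(1)}{\Gamma\,I\,M^{1+\alpha}}\sum_{x\in A,\,y\notin A}\Cap(x,y)\;.
\]
\end{theorem}

Let $Q=\sum_{y\ne0}q(0,y)$. Define the time scale and the generator of the condensate by
\[
\theta=\frac{\Gamma\,I\,M^{1+\alpha}}{Q}\;,\qquad(\mf Lf)(x)=\frac1Q\sum_{y\ne x}q(x,y)\{f(y)-f(x)\}\;.
\]
For $f:V\to\bb R$, let $Jf=\sum_xf(x)\mb 1_{\ms E^x}$.

\begin{theorem}\label{mt2}
Let $\alpha>1$ and assume {\rm(A)}, {\rm(B)}. For every $T>0$,
\[
\lim_{N\to\infty}\ \sup_{t\le T}\ \sup_{\|f\|_\infty\le1}\big\|\mc P_{\theta t}Jf-Je^{t\mf L}f\big\|_{L^1(\mu)}=0\;.
\]
\end{theorem}

We come to the main result, which concerns the totally asymmetric process. The trace on $\ms E$ of a trajectory is obtained by deleting the time it spends in $\Delta$. Let $X^{N,s}_t=x/L\in\bb R/\bb Z$ if the trace of $\eta(s+\cdot)$ is in $\ms E^x$ at time $\theta t$. Let $\bb P_{\mf b}$ be the law of the process on $\bb R/\bb Z$ which starts from the measure $\mf b$ and jumps at rate one to independent uniformly distributed points.

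\begin{theorem}\label{mt3}
Consider the totally asymmetric process with $\alpha>2$, $L\to\infty$ and $\liminf N/L>\rho_c$. Fix $0<\epsilon<\alpha-2$ and let $t_N=N^{2+\epsilon}$, so that $t_N\ll\theta$. Put $\mf b_\eta(x)=\mb P_\eta[\eta(t_N)\in\ms E^x]$.
\begin{enumerate}
\item[({\bf M1})] We have
\[
\lim_{N\to\infty}\max_{\eta\in E_N}\Big\|\mb P_\eta[\eta(t_N)\in\cdot\,]-\sum_x\mf b_\eta(x)\,\mu^x\Big\|_{\rm TV}=0\;.
\]
\item[({\bf M2})] Let $\xi_N\in E_N$ be any sequence. Along every subsequence on which $\sum_x\mf b_{\xi_N}(x)\delta_{x/L}$ has a weak limit $\mf b$, the law of $X^{N,t_N}$ under $\mb P_{\xi_N}$ converges to $\bb P_{\mf b}$ in the Skorohod topology.

Moreover, there are sets $\ms G^x\subset\ms E^x$, translates of each other, with $\mu(\bigcup_x\ms G^x)\to1$ and the following property. If $\xi_N\in\ms G^{x_N}$ and $x_N/L\to u$, then the law of $X^{N,0}$ under $\mb P_{\xi_N}$ converges to $\bb P_{\delta_u}$.
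\item[({\bf M3})] We have $\displaystyle\lim_{N\to\infty}\max_{\eta\in E_N}\sup_{t\ge t_N}\mb P_\eta[\eta(t)\in\Delta]=0$.
\end{enumerate}
\end{theorem}

If $N/L\to\varrho\in(\rho_c,\infty)$, then $\theta\sim\Gamma I(\varrho-\rho_c)^{1+\alpha}L^\alpha$. This is formula (5.5) of \cite{gol}, once the tail constant of their single site measure is replaced by ours.

Two questions are left open. For initial configurations outside the sets $\ms G^x$, we do not determine the law $\mf b_\eta$ of the well selected before time $t_N$. For walks which are not totally asymmetric, Theorem \ref{mt2} covers only initial configurations which are typical for $\mu$.

\section{The stationary state}\label{static}

We assume (A) in this section. Considering separately the cases $\alpha<2$, $\alpha=2$ and $\alpha>2$, we see that $\rho=o(M)$ and that for every $\kappa>0$
\begin{equation}\label{center}
L\,\big|E[\zeta_1;\zeta_1\le\kappa M]-\rho\big|=o(M)\;,\qquad L\,P[\zeta_1>\kappa M]=O(\beta_N)\;.
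\end{equation}

\begin{lemma}\label{var}
Let $Y=\sum_{i\le k}c_i(\zeta_i-\rho)$. Uniformly in $k\le L$ and $|c_i|\le1$, $Y/M\to0$ in probability and $E[Y^2;\,S_k\le\rho k+2M]=o(M^2)$.
\end{lemma}

\begin{proof}
Let $Y_c=\sum_ic_i(\zeta_i\mb 1\{\zeta_i\le M\}-\rho)$ and $B=\sum_i\zeta_i\mb 1\{\zeta_i>M\}$, so that $|Y|\le|Y_c|+B$. By (A) and \eqref{center}, $E[Y_c^2]=o(M^2)$ and $P[B>0]\to0$. Let $Y_1$ be $Y_c$ for $c_i\equiv1$. On the event $S_k\le\rho k+2M$ we have $B=S_k-\rho k-Y_1\le 2M\mb 1\{B>0\}+|Y_1|$.
\end{proof}

The next lemma is a local large deviation estimate of a well known type, see \cite{dds}. We prove it in the range which we need.

\begin{lemma}\label{lld}
Fix $0<\epsilon<1$. Uniformly in $k\in\{L-1,L\}$ and in the integers $n$ such that $m=n-\rho k\in[\epsilon M,2M]$,
\[
P[S_k=n]=(1+o(1))\,\frac{k}{\Gamma m^\alpha}\;.
\]
\end{lemma}

\begin{proof}
Choose $K$ with $K\epsilon/2>1+1/(\alpha-1)$, and $\kappa<\min\{\epsilon/2,1/(2K)\}$. Call a summand large if it exceeds $\kappa M$. The event that exactly one summand is large contributes
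\[
k\,E\big[\nu(n-S_{k-1});\ n-S_{k-1}>\kappa M,\ \max_{i<k}\zeta_i\le\kappa M\big]=(1+o(1))\frac k{\Gamma m^\alpha}\;,
\]
by Lemma \ref{var} and bounded convergence. The event that at least two are large contributes at most $k^2P[\zeta_1>\kappa M]\max_{j>\kappa M}\nu(j)=o(kM^{-\alpha})$.

Suppose that no summand is large, and let $t=KM^{-1}\log(1/\beta_N)$. Splitting the expectation at $\zeta_1=1/t$ and using (A),
\[
Lt^2E[\zeta_1^2e^{t\zeta_1};\zeta_1\le\kappa M]\le eLt^2\sum_{j\le M}j^2\nu(j)+CLM^2t^{\alpha+1}\beta_N^{-1/2}=o(\log(1/\beta_N))\;.
\]
The inequality $e^x\le1+x+x^2e^x$ for $x\ge0$, \eqref{center} and Chebyshev's inequality give, for $k'\le L$,
\[
P\big[S_{k'}-\rho k'\ge\epsilon M/2,\ \max_{i\le k'}\zeta_i\le\kappa M\big]\le\beta_N^{K\epsilon/2-o(1)}\;.
\]
Divide the summands in two halves. If $S_k=n$, one half satisfies the previous event and, given this half, the sum of the other one has a prescribed value. For $|s|\le\pi$ the characteristic function of $\nu$ satisfies $1-|\hat\nu(s)|^2\ge\nu(0)\sum_j\nu(j)(1-\cos js)\ge c|s|^{\alpha-1}$. By Fourier inversion, the prescribed value has probability at most $CL^{-1/(\alpha-1)}=CM^{-1}\beta_N^{-1/(\alpha-1)}$. By the choice of $K$, the total is $o(\beta_N/M)=o(kM^{-\alpha})$.
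\end{proof}

In particular,
\begin{equation}\label{Z}
Z=(1+o(1))\,\frac L{\Gamma M^\alpha}\;.
\end{equation}
Under $\mu$, the coordinates other than $x$ have density $\nu(N-S_{L-1})/Z$ with respect to $\nu$. By Lemma \ref{var} and \eqref{center}, $L\mu(\ms E^x)\to1$ if $\ell_N/M\to0$ slowly enough, so that $\mu(\Delta)\to0$. In the same way $L\mu(\eta_x\ge\epsilon M)\to1$ for $0<\epsilon<1$. Hence, for our sequence $\ell_N$,
\begin{equation}\label{wells}
\mu(\ms E^x)=\frac{1+o(1)}L\;,\qquad\mu(\eta_x\ge\epsilon M,\ \eta\notin\ms E^x)=\frac{o(1)}L\;.
\end{equation}

\section{A test function}\label{test}

We assume (A) and (B). Norms of functions on $V$ refer to the uniform probability measure.

\begin{proposition}\label{key}
There is a sequence $\delta_N\to0$ and, for each $f:V\to\bb R$, a function $F:E_N\to\bb R$ such that:
\begin{enumerate}
\item[(a)] for every $h:E_N\to\bb R$,
\[
\big|\<h,\theta\mc LF-J\mf Lf\>\big|\le\delta_N\big\{\|f\|_1\|h\|_\infty+\|f\|_2\sqrt{\theta D(h)}\big\}\;;
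\]
\item[(b)] $\|F-Jf\|_{L^1(\mu)}\le\delta_N\|f\|_\infty$;
\item[(c)] if $N=O(M)$, then $|F-Jf|\le\delta_N\|f\|_\infty$ on $\ms E$.
\end{enumerate}
\end{proposition}

For $\xi\in E_{N-1}$, put $\pi(\xi)=\nu(\xi)/Z$ and $h_z=h(\xi+\mf d_z)$. Write $E^\pi$ for the sum over $E_{N-1}$ with weights $\pi$, and let $(\mc Ae)(z)=\sum_{z'}p(z,z')(e_z-e_{z'})$. Since $\mu(\xi+\mf d_z)g(\xi_z+1)=\pi(\xi)$,
\begin{equation}\label{form}
\<h,-\mc LF\>=E^\pi\sum_zh_z\,(\mc AF_\cdot)(z)\;,\qquad D(h)=\frac12E^\pi\sum_{z,z'}p(z,z')(h_{z'}-h_z)^2\;.
\end{equation}
As $p$ is doubly stochastic, $\sum_zh_z(\mc Ae)(z)=\sum_{z,z'}p(z,z')(h_{z'}-h_z)e_{z'}$. By Schwarz's inequality, for any functions $e_z(\xi)$,
\begin{equation}\label{sector}
\Big(E^\pi\sum_zh_z(\mc Ae)(z)\Big)^2\le2D(h)\;E^\pi\sum_ze_z^2\;.
\end{equation}
This is our substitute for the sector condition.

\begin{proof}[Proof of Proposition \ref{key}]
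We fix $0<\epsilon<1/4$, and let it vanish at the end.

\smallskip\noindent{\bf Step 1: The function.} Let $I_\epsilon=\int_\epsilon^{1-\epsilon}s^\alpha(1-s)^\alpha ds$ and
\[
W(u)=\frac1{I_\epsilon}\int_{[0,u]\cap[\epsilon,1-\epsilon]}s^\alpha(1-s)^\alpha\,ds\;,\qquad\nabla W(i)=W\Big(\frac{i+1}M\Big)-W\Big(\frac iM\Big)\;.
\]
Let $G(n)=\nu(0)+\dots+\nu(n)$ and $b(n)=G(n)/\nu(n)$. Then $b(n)\le\Gamma a(n)$, $b(n)\sim\Gamma n^\alpha$, and
\begin{equation}\label{b}
g(n)\,b(n-1)=b(n)-1\;,\qquad n\ge0\;,
\end{equation}
where the left hand side is $0$ for $n=0$. It follows that $|b(n+1)-b(n)|\le C(1+n)^{\alpha-1}$. Fix a Lipschitz function $\chi:\bb R\to[0,1]$, equal to $1$ on $[3/4,5/4]$ and to $0$ outside $(1/2,2)$. Set
\[
w(i,j)=c_N\,b(i)\,b(j)\,\chi\Big(\frac{i+j+1}M\Big)\;,\qquad c_N=\frac1{\Gamma^2IM^{2\alpha+1}}\;,
\]
and $\nabla w(i,j)=w(i+1,j)-w(i,j)$.

For $x\ne y$, let $f^{xy}$ be the function which coincides with $f$ on $\{x,y\}$ and is harmonic for $p$ elsewhere. Then $|f^{xy}|\le|f(x)|\vee|f(y)|$ and
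\begin{equation}\label{harm}
\mc Af^{xy}=q(x,y)\{f(x)-f(y)\}(\mb 1_x-\mb 1_y)\;.
\end{equation}
Let $Y_{xy}(\eta)=\sum_{z\ne x,y}f^{xy}(z)(\eta_z-\rho)$ and define, on all of $\bb N^V$,
\begin{equation}\label{F}
F(\eta)=\sum_xf(x)W(\eta_x/M)+\sum_{\{x,y\}}w(\eta_x,\eta_y)\,Y_{xy}(\eta)\;,
\end{equation}
where the second sum is over unordered pairs of distinct sites. Adding a particle at $z$ gives the exact identity
\begin{equation}\label{grad}
F(\xi+\mf d_z)=F(\xi)+\sum_{\{x,y\}}w(\xi_x,\xi_y)f^{xy}(z)+e_z(\xi)\;,
\end{equation}
where $e_z=f(z)(T_1-T_2)+T_3$ and
\[
T_1=\nabla W(\xi_z)\;,\qquad T_2=\sum_{y\ne z}w(\xi_z,\xi_y)\;,\qquad T_3=\sum_{y\ne z}\nabla w(\xi_z,\xi_y)Y_{zy}(\xi)\;.
\]

\smallskip\noindent{\bf Step 2: The main term.} Insert \eqref{grad} in \eqref{form}. The term $F(\xi)$ is annihilated by $\mc A$. By \eqref{harm}, the sum over pairs contributes
\[
\mc B=\sum_{\{x,y\}}q(x,y)\{f(x)-f(y)\}\,E^\pi\big[w(\xi_x,\xi_y)(h_x-h_y)\big]\;.
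\]
Returning to the variable $\eta$ and using \eqref{b}, the last factor equals
\[
c_N\big\<h,\{b(\eta_x)-b(\eta_y)\}\,\chi([\eta_x+\eta_y]/M)\big\>\;.
\]
Hence, summing now over ordered pairs,
\[
\theta\mc B=\sum_{x\ne y}\frac{q(x,y)}Q\{f(x)-f(y)\}\<h,R_{xy}\>\;,\qquad R_{xy}=\frac{b(\eta_x)}{\Gamma M^\alpha}\,\chi\Big(\frac{\eta_x+\eta_y}M\Big)\;.
\]
Since $\sum_{i+j=m}G(i)\nu(j)\le1$ for all $m$, we have $E_\mu[R_{xy}]\le(\Gamma M^\alpha Z)^{-1}=(1+o(1))/L$. Moreover, $R_{xy}\ge0$, and $R_{xy}\to1$ uniformly on $\ms E^x$. By \eqref{wells}, $\|R_{xy}-\mb 1_{\ms E^x}\|_{L^1(\mu)}=o(1/L)$. Therefore,
\begin{equation}\label{main}
|\theta\mc B+\<h,J\mf Lf\>|\le o(1)\,\|f\|_1\|h\|_\infty\;.
\end{equation}

\smallskip\noindent{\bf Step 3: The error.} Let $\kappa_N=(L-1)/(\Gamma^2ZM^{2\alpha+1})$. By (B) and \eqref{Z}, $\theta L\kappa_N\le C$. We have $w+M|\nabla w|\le C\bar w$, where
\[
\bar w(i,j)=M^{-2\alpha}(1+i)^{\alpha-1}(1+j)^\alpha\,\mb 1\{i+j\le2M\}\;.
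\]
Let $z$, $y$, $y'$ be distinct sites. In each of the next two lines, $\Psi\ge0$ is a function of the coordinates which do not appear in $\bar w$:
\begin{align}
E^\pi[\bar w(\xi_z,\xi_y)^2\,\Psi]&\le C\kappa_NL^{-1}\,E[\Psi;S_{L-2}\le N]\;,\label{diag}\\
E^\pi[\bar w(\xi_z,\xi_y)\bar w(\xi_z,\xi_{y'})\,\Psi]&\le C\kappa_N\beta_NL^{-2}\,E[\Psi;S_{L-3}\le N]\;.\label{off}
\end{align}
To see this, fix those coordinates. For \eqref{diag}, sum the bound $\nu(i)\nu(j)\bar w(i,j)^2\le CM^{-3\alpha}(1+i)^{\alpha-2}$ over $i\le2M$; the value of $j$ is determined by the total mass. For \eqref{off}, sum $\nu(i)\nu(j)\nu(j')\bar w(i,j)\bar w(i,j')\le CM^{-4\alpha}(1+i)^{\alpha-2}$ over $i,j\le2M$.

Expand $T_3^2$. For the diagonal terms use \eqref{diag} and Lemma \ref{var}. In an off-diagonal term $\xi_y,\xi_{y'}\le2M$, so that removing the site $y'$ from $Y_{zy}$ changes it by at most $3M\|f^{zy}\|_\infty$, and likewise with $y$, $y'$ exchanged. We may then use \eqref{off} and Lemma \ref{var}. This gives
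\[
E^\pi[T_3^2]\le o(\kappa_N)\{f(z)^2+\|f\|_2^2\}\;.
\]

By Lemma \ref{lld} and a Riemann sum,
\[
E^\pi[T_1^2]=\frac1Z\sum_i\nu(i)\,\nabla W(i)^2\,P[S_{L-1}=N-1-i]=\kappa_N\{I_\epsilon^{-1}+o(1)\}\;.
\]
For any function $\varphi$, with $m=N-S_{L-2}$,
\[
\sum_{y\ne z}E^\pi[(w\varphi)(\xi_z,\xi_y)]=\frac{\kappa_N}I\,E\Big[\chi(m/M)\sum_{i+j=m-1}G(i)G(j)\varphi(i,j)\Big]\;.
\]
For $\varphi(i,j)=\nabla W(i)$ and for $\varphi=w$, the variable in brackets is bounded. It tends to $1$ in probability because $m/M$ does. By \eqref{off}, the off-diagonal part of $E^\pi[T_2^2]$ is $O(\kappa_N\beta_N)$. Thus $E^\pi[T_1T_2]$ and $E^\pi[T_2^2]$ are both equal to $\kappa_N\{I^{-1}+o(1)\}$. Altogether,
\[
\theta\,E^\pi\sum_ze_z^2\le C\|f\|_2^2\,\{I_\epsilon^{-1}-I^{-1}+o(1)\}\;.
\]
With \eqref{sector} and \eqref{main}, this proves (a) if $\epsilon=\epsilon_N\to0$ slowly enough.

\smallskip\noindent{\bf Step 4: The values of $F$.} It is enough to prove (b) and (c) for fixed $\epsilon$. For large $N$ the first sum in \eqref{F} differs from $Jf$ by at most $\|f\|_\infty\sum_x\mb 1\{\eta_x\ge\epsilon M,\eta\notin\ms E^x\}$. The last sum vanishes on $\ms E$, and its mean is $o(1)$ by \eqref{wells}. By Lemma \ref{var}, the $L^1(\mu)$ norm of the second sum in \eqref{F} is at most
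\[
L^2\,(c_N/Z)\,2M\,o(M)\,\|f\|_\infty=o(\beta_N)\|f\|_\infty\;.
\]
This proves (b). On $\ms E^x$ only the pairs which contain $x$ contribute to this second sum. There, $|Y_{xy}|\le2N\|f\|_\infty$ and $\sum_{y\ne x}w(\eta_x,\eta_y)\le CM^{-1-\alpha}(L+\ell_N^{\alpha-1}N)$. This proves (c).
\end{proof}

\section{Proof of Theorems \ref{mt1} and \ref{mt2}}

\begin{proof}[Proof of Theorem \ref{mt1}]
By symmetry we may assume that $|A|\le L/2$. Let $\mc C$ be the capacity and $d_A=(LQ)^{-1}\sum_{x\in A,y\notin A}q(x,y)$. We must show that $\theta\mc C=(1+o(1))d_A$.

Let $h(\eta)$ be the probability that the adjoint process started at $\eta$ hits $\ms E(A)$ before $\ms E(A^c)$. The measure $-\mu\,\mc L^*h$ vanishes on $\Delta$, is positive with mass $\mc C$ on $\ms E(A)$, and is negative with mass $-\mc C$ on $\ms E(A^c)$. In particular, $D(h)=\mc C$. Apply Proposition \ref{key} to $f=\mb 1_A$. By (c), $\<h,-\mc LF\>=(1+o(1))\mc C$. On the other hand, $\<h,-J\mf Lf\>=\mu(\ms E)d_A$, and $\|f\|_1=\|f\|_2^2\le Cd_A$ by (B). Hence, by (a),
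\[
\big|(1+o(1))\theta\mc C-\mu(\ms E)d_A\big|\le o(1)\big\{d_A+\sqrt{d_A\,\theta\mc C}\big\}\;,
\]
which gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt2}]
Let $|h|\le1$ and $h^s=\mc P^*_{\theta s}h$. Then $|h^s|\le1$ and $\int_0^\infty\theta D(h^s)\,ds\le1/2$. Moreover, $\<h,\mc P_{\theta t}F-F\>=\int_0^t\<h^s,\theta\mc LF\>\,ds$. By Proposition \ref{key} and duality,
\[
\Big\|\mc P_{\theta t}Jf-Jf-\int_0^t\mc P_{\theta s}J\mf Lf\,ds\Big\|_{L^1(\mu)}\le\delta_N(2+t+\sqrt t)\|f\|_\infty\;.
\]
Let $d(t)$ be the supremum over $f$ in the statement. Since $e^{t\mf L}f=f+\int_0^te^{s\mf L}\mf Lf\,ds$ and $\|\mf Lf\|_\infty\le2\|f\|_\infty$, we get $d(t)\le\delta_N(2+t+\sqrt t)+2\int_0^td(s)\,ds$. It remains to apply Gronwall's lemma.
\end{proof}

We close this section by checking (B) for lattice walks.

\begin{lemma}\label{walks}
Let $p$ be a probability on $\bb Z^d\setminus\{0\}$ with mean $v$, whose support is finite and generates the group $\bb Z^d$. If $v\ne0$ or $d\ge3$, its projections on $(\bb Z/n\bb Z)^d$ satisfy {\rm(B)} uniformly in large $n$.
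\end{lemma}

\begin{proof}
The mean commute time between $0$ and $x$ is $L/q(0,x)$. By Fourier inversion, with $k$ running over the nonzero points of $(2\pi/n)\bb Z^d\cap(-\pi,\pi]^d$,
\[
\frac1{q(0,x)}=\frac2L\sum_k(1-\cos k\cdot x)\,{\rm Re}\,\frac1{1-\hat p(k)}\le\frac CL\sum_k\frac{|k|^2}{|k|^4+(v\cdot k)^2}\;.
\]
We used that ${\rm Re}(1-\hat p(k))$ is of order $|k|^2$ and that ${\rm Im}\,\hat p(k)=v\cdot k+O(|k|^3)$. The right hand side is bounded if $d\ge3$, and if $d=1$ and $v\ne0$. Let $d=2$ and, say, $v_1\ne0$. The summand is bounded if $k_2=0$, and is at most $C+Ck_2^2/(k_2^4+(v\cdot k)^2)$ otherwise. The sum of this bound over $k_1$ is at most $C(n+k_2^{-2})$, so that the whole sum is $O(n^2)$.
\end{proof}

\section{Thermalization}\label{therm}

In this section the process is totally asymmetric, $\alpha>2$ and $\liminf N/L>\rho_c$. Thus $L\le CN$ and $M\ge c_0N$ for some $c_0>0$.

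\begin{proposition}\label{mix}
For every $\epsilon>0$, $\|m\mc P_{N^{2+\epsilon}}-\mu\|_{\rm TV}\to0$ uniformly over the translation invariant probability measures $m$ on $E_N$.
\end{proposition}

Let $f^t$ be the density of $m\mc P_t$ with respect to $\mu$. Assume that $f^0\le e^H$, where $H\ge\log N$. Then $f^t\le e^H$ for all $t$, and the usual entropy production bound gives $\int_0^\infty D(\sqrt{f^t})\,dt\le H$. For a time $T$, let $\bar E$ be the expectation under $T^{-1}\int_0^Tf^t\mu\,dt$. We often omit $t$, and write $f_z=f(\xi+\mf d_z)$ as before. For any function $\Psi$,
\begin{equation}\label{ta}
\<f,\mc L\Psi\>=E^\pi\sum_z(f_{z-1}-f_z)\Psi_z=E^\pi\sum_zf_z(\Psi_{z+1}-\Psi_z)\;.
\end{equation}
We use the following version of \eqref{sector}. If $K\ge1$ and $|e_z(t,\xi)|\le1+\xi_z\wedge K$, then
\begin{equation}\label{loc}
\frac1T\int_0^T\Big|E^\pi\sum_z(f_{z-1}-f_z)e_z\Big|\,dt\le C\sqrt{NKH/T}\;.
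\end{equation}
Indeed, factor $f_{z-1}-f_z$ as a difference of squares and apply Schwarz's inequality. Since $g\le2^\alpha$ and $\sum_z(1+\eta_z\wedge K)^2\le CNK$ on $E_N$, we have $E^\pi\sum_z(f_{z-1}+f_z)e_z^2\le CNK$.

We first show that large clusters are present. Let $n_r(\eta)=\#\{x:r<\eta_x\le2r\}$.

\begin{lemma}\label{coarse}
{\rm(a)} If $r\ge1$ and $NrH\le T$, then
\[
\bar E[n_r(n_r-1)]\le C(N/r)^2\big\{r^{2-\alpha}+\sqrt{NrH/T}\big\}\;.
\]
{\rm(b)} There is $c_1>0$ such that, if $1\le R\le c_1N$ and $NRH/T\to0$, then for large $N$
\[
\bar E\sum_x\eta_x\mb 1\{\eta_x>2R\}\ge c_1N\;.
\]
\end{lemma}

\begin{proof}
(a) Let $\chi_1:\bb R\to[0,1]$ be Lipschitz, equal to $1$ on $[2,4]$ and to $0$ outside $(1,8)$. Let $(x,y]$ be the arc $\{x+1,\dots,y\}$, and put
\[
\varphi(i,j)=\frac{(j-i)\,a(i)\,a(j)}{r^{2\alpha}}\,\chi_1\Big(\frac{i+j+1}r\Big)\;,\qquad\Psi(\eta)=\sum_{x\ne y}\varphi(\eta_x,\eta_y)\sum_{z\in(x,y]}\eta_z\;.
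\]
The function $\varphi$ is antisymmetric. Since $\alpha>2$, we have $|\varphi(i,j)|\le Cr^{-1}(1+i)(1+j)$ and $|\varphi(i+1,j)-\varphi(i,j)|\le Cr^{-2}(1+i\wedge r)(1+j)$. Hence $|\Psi|\le CN^3/r$ and
\[
\Psi_z=\Psi(\xi)+\sum_{x\ne y}\varphi(\xi_x,\xi_y)\mb 1\{z\in(x,y]\}+e_z\;,\qquad|e_z|\le C(N/r)^2(1+\xi_z\wedge r)\;.
\]
In \eqref{ta}, the middle term contributes $\sum_{x\ne y}E^\pi[\varphi(\xi_x,\xi_y)(f_x-f_y)]$. This is equal to $\<f,\sum_{x\ne y}\psi(\eta_x,\eta_y)\>$, where
\begin{align*}
\psi(i,j)&=g(i)\varphi(i-1,j)-g(j)\varphi(i,j-1)\\
&=r^{-2\alpha}a(i)a(j)\,\chi_1([i+j]/r)\,\big\{2-(i+j+1)\mb 1\{ij=0\}\big\}\;.
\end{align*}
At most $N/r$ sites hold more than $r$ particles. Therefore $\sum_{x\ne y}\psi(\eta_x,\eta_y)\ge2n_r(n_r-1)-CLNr^{-\alpha}$. The time average of $\<f,\mc L\Psi\>$ is at most $2\|\Psi\|_\infty/T$, and (a) follows from \eqref{loc}.

(b) By (a) and since $n_r\le N/r$,
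\[
\bar E[rn_r/N]\le C\big\{r^{1-\alpha/2}+(r/N)^{1/2}+(NrH/T)^{1/4}\big\}\;.
\]
Sum over $r=2^jr_0<2R$, $j\ge0$. If the constant $r_0$ is large and $c_1\le c_0/2$ is small, the sites with $r_0<\eta_x\le2R$ hold on average at most $c_0N/4$ particles. As $N-\rho_cL\ge c_0N$, it remains to prove that
\begin{equation}\label{block}
L\,\bar E[\eta_1;\eta_1\le r_0]\le\rho_cL+o(N)\;.
\end{equation}
This is clear along subsequences on which $N/L\to\infty$. Suppose that $N/L$ is bounded, and fix $k$. The laws of $(\eta_1,\dots,\eta_k)$ under $\bar E$ are tight. By convexity, their densities $\bar u$ with respect to $\nu$ satisfy
\[
\sum_\zeta\nu(\zeta)\big\{\sqrt{\bar u(\zeta+\mf d_{z+1})}-\sqrt{\bar u(\zeta+\mf d_z)}\big\}^2\le2H/T\to0\;,\qquad1\le z<k\;.
\]
Hence every limit point is a mixture of the laws $P[\,\cdot\,|\,S_k=n]$. Fix $\delta>0$, and let $B$ be the event $\sum_{i\le k}\zeta_i\mb 1\{\zeta_i\le r_0\}>(\rho_c+\delta)k$. It can meet $\{S_k=n\}$ only if $n>(\rho_c+\delta)k$. In that case, for large $k$, $P[S_k=n]\ge\nu(n)P[S_{k-1}\le n]\ge\nu(n)/2$. On $\{S_k=n\}$ some summand is at least $n/k$. Applying Hoeffding's inequality to the other ones, we get $P[B,S_k=n]\le k\,\nu(\lceil n/k\rceil)e^{-ck}$, where $c$ depends on $\delta$ and $r_0$. Thus $\sup_nP[B\,|\,S_k=n]\le2k^{1+\alpha}e^{-ck}$. Letting $k\to\infty$ and then $\delta\to0$ proves \eqref{block}.
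\end{proof}

We now look at the configuration from a large cluster. Let $\gamma(t)=\min\{1,(t-1)_+\}$, let $1\le R\le N$ be an integer, and consider two choices of a weight $\omega$ and a level $K$:
\[
\text{(i)}\ \ \omega(n)=\gamma(n/R)^2\,\frac nN\,,\ K=R\;;\qquad\text{(ii)}\ \ \omega(n)=\gamma(n/R)^2\Big(\frac nN\Big)^\alpha,\ K=N\;.
\]
For $0\le y<L$ and $\zeta\in\bb N^y$, define
\[
u^y(\zeta)=\frac L{\nu(\zeta)}\sum_{\eta\in E_N:\ (\eta_1,\dots,\eta_y)=\zeta}\mu(\eta)f(\eta)\,\omega(\eta_0)\;,\qquad v^y=1+u^y\;.
\]
The function $u^{y-1}$ is the $\nu$-average of $u^y$ over its last coordinate. By translation invariance, $u^0=\<f,\sum_x\omega(\eta_x)\>\le1$. The function $u=u^{L-1}$ is given by
\begin{equation}\label{u}
u(\eta_1,\dots,\eta_{L-1})=LZ^{-1}\nu(\eta_0)\,\omega(\eta_0)f(\eta)\;,\qquad\eta\in E_N\;,
\end{equation}
and vanishes on configurations with more than $N$ particles. By \eqref{Z}, $0\le\log v^y\le CH$.

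Let $\Ent(v)=E_\nu[v\log v]-E_\nu[v]\log E_\nu[v]$ and $\Lambda(s,t)=s\log(s/t)-s+t$, with $\Lambda(0,0)=0$. The function $\Lambda$ is convex and homogeneous of degree one, hence subadditive. Moreover,
\begin{equation}\label{Lam}
(\sqrt s-\sqrt t)^2\le\Lambda(s,t)\le C\{1+\log_+(s/t)\}(\sqrt s-\sqrt t)^2\;.
\end{equation}
Put $\tilde\omega(n)=g(n)\omega(n-1)$ and $\lambda(n)=\Lambda(\tilde\omega(n),\omega(n))$. For $n\le R$, $\lambda(n)=0$. For $n>R$, with $s=1$ in case (i) and $s=\alpha$ in case (ii),
\[
\tilde\omega(n)=\gamma([n-1]/R)^2\,(n/N)^s\,[n/(n-1)]^{\alpha-s}\le2^\alpha\omega(n)\;.
\]
Hence, by \eqref{Lam},
\begin{equation}\label{defect}
NK\sum_x\lambda(\eta_x)\le\begin{cases}C\,N/R&\text{in case (i),}\\ C\,(R/N)^{\alpha-2}\,n_R(\eta)&\text{in case (ii).}\end{cases}
\end{equation}

\begin{lemma}\label{ent}
In both cases, if $NKH\le T$,
\[
\frac1T\int_0^T\Ent(1+u)\,dt\le C\log N\Big\{NK\,\bar E\sum_x\lambda(\eta_x)+H\sqrt{\frac{NKH}T}+\frac NK\mb 1\{K<N\}\Big\}\;.
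\]
\end{lemma}

\begin{proof}
Let $\sigma(n)=(1+n\wedge K)^2$ and
\[
\mc I(t)=\sum_{y=1}^{L-1}E_\nu\Big[\sigma(\zeta_y)\big\{\sqrt{v^y(\zeta+\mf d_y)}-\sqrt{v^y(\zeta)}\big\}^2\Big]\;.
\]

\smallskip\noindent{\bf Step 1: A weighted entropy balance.} Let $\Phi(s)=(1+s)\log(1+s)-s$ and $\mc H(t)=\sum_{y=1}^{L-1}E_\nu[\sigma(\zeta_y)\Phi(u^y)]$. Since $0\le\Phi(s)\le s\log(1+s)$ and $\sum_y\sigma(\eta_y)\le CNK$, we have $0\le\mc H\le CNKH$. By the forward equation,
\[
\mc H'(t)=L\sum_y\<f,\mc L\Theta^y\>\;,\qquad\Theta^y(\eta)=\omega(\eta_0)\,\sigma(\eta_y)\log v^y(\eta_1,\dots,\eta_y)\;.
\]
We insert in \eqref{ta} the decomposition
\[
\Theta^y(\xi+\mf d_z)=\omega(\xi_0)\sigma(\xi_y)\log v^y(\xi+\mf d_z)+e^y_z(\xi)\;,
\]
in which $e_z^y$ vanishes unless $z\in\{0,y\}$.

Consider the terms $e^y_z$. As $f$ is translation invariant, the factor $L$ may be replaced by a sum over all translations. Their total contribution is then $E^\pi\sum_z(f_{z-1}-f_z)e_z$, where
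\[
|e_z|\le CH\Big\{|\omega(\xi_z+1)-\omega(\xi_z)|\sum_y\sigma(\xi_y)+|\sigma(\xi_z+1)-\sigma(\xi_z)|\sum_x\omega(\xi_x)\Big\}\;.
\]
The increment $\omega(n+1)-\omega(n)$ is at most $CN^{-1}\mb 1\{n\ge R\}$ in case (i), and at most $CN^{-\alpha}(1+n)^{\alpha-1}\le CN^{-2}(1+n)$ in case (ii). In both cases $|e_z|\le CH(1+\xi_z\wedge K)$, so that \eqref{loc} applies.

For the other term, fix $y$, use the second form of \eqref{ta}, and sum first over the configurations $\xi$ with $(\xi_1,\dots,\xi_y)=\zeta$. Let $\tilde u^y$ be defined as $u^y$, with $\tilde\omega$ in place of $\omega$. Write $\tilde v=1+\tilde u^y(\zeta)$, $v_z=v^y(\zeta+\mf d_z)$ for $1\le z\le y$, and $v_0=v_{y+1}=v^y(\zeta)$. The sum of $L\pi(\xi)\omega(\xi_0)f_z$ over these $\xi$ is $\nu(\zeta)(v_z-1)$ for $1\le z\le y$, and $\nu(\zeta)(\tilde v-1)$ for $z=0$. The other values of $z$ do not contribute, and the constants $-1$ cancel by telescoping. We obtain
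\[
\sum_\zeta\nu(\zeta)\sigma(\zeta_y)\Big\{\tilde v\log\frac{v_1}{v_0}+\sum_{z=1}^yv_z\log\frac{v_{z+1}}{v_z}\Big\}\;.
\]
The first term in braces is at most $v_1-v_0+\Lambda(\tilde v,v_0)$. A term with $1\le z<y$ is at most $v_{z+1}-v_z$. The last one equals $v_0-v_y-\Lambda(v_y,v_0)$. The expression in braces is thus at most $\Lambda(\tilde v,v_0)-\Lambda(v_y,v_0)$. By subadditivity,
\[
\sum_\zeta\nu(\zeta)\sigma(\zeta_y)\Lambda(\tilde v,v_0)\le L\,\<f,\sigma(\eta_y)\lambda(\eta_0)\>\;.
\]
Summing over $y$, integrating in time and using \eqref{Lam} and $NKH\le T$, we get
\begin{equation}\label{flux}
\frac1T\int_0^T\mc I(t)\,dt\le CNK\,\bar E\sum_x\lambda(\eta_x)+CH\sqrt{NKH/T}\;.
\end{equation}

\smallskip\noindent{\bf Step 2: One site.} We need Hardy's inequality
\[
\sum_n\nu(n)\{\phi(n)-\phi(0)\}^2\le C\sum_k\nu(k)(1+k)^2\{\phi(k+1)-\phi(k)\}^2\;.
\]
It follows from $\{\phi(n)-\phi(0)\}^2\le C\sqrt n\sum_{k<n}\sqrt{1+k}\,\{\phi(k+1)-\phi(k)\}^2$ by exchanging the sums.

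Fix $\zeta_1,\dots,\zeta_{y-1}$, let $v(n)=v^y(\zeta_1,\dots,\zeta_{y-1},n)$, and let $\bar v$ be its $\nu$-average. Since $v\ge1$ and $v(n)=1$ for $n>N$, we have $v\le CN^\alpha\bar v$. By \eqref{Lam},
\[
\Ent(v)=E_\nu[\Lambda(v,\bar v)]\le C\log N\;E_\nu[(\sqrt v-\sqrt{\bar v})^2]\le2C\log N\;{\rm Var}_\nu(\sqrt v)\;.
\]
Apply Hardy's inequality to $\sqrt{v(n)}$ if $K=N$, and to $\sqrt{v(n\wedge K)}$ if $K<N$. As $v(0)\le\Gamma\bar v$, the variance is at most
\[
C\sum_n\nu(n)\sigma(n)\big\{\sqrt{v(n+1)}-\sqrt{v(n)}\big\}^2+\mb 1\{K<N\}\sum_{n>K}\nu(n)\{v(n)+\Gamma\bar v\}\;.
\]
Average over $\zeta_1,\dots,\zeta_{y-1}$ and sum over $y$. By the chain rule the entropies add up to $\Ent(1+u)$. The first terms add up to $C\mc I$. Since at most $N/K$ sites hold more than $K$ particles, the sums over $n>K$ add up to at most $N/K+CLK^{1-\alpha}\le CN/K$. The lemma now follows from \eqref{flux}.
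\end{proof}

\begin{proof}[Proof of Proposition \ref{mix}]
Let $0<\epsilon<1$, $\delta=\epsilon/12$ and $T=N^{2+\epsilon}$. All densities below are translation invariant probability densities. The estimates hold along arbitrary sequences of such densities, and are therefore uniform. Since $\mu(\eta)\ge\nu(\eta)\ge\Gamma^{-L}e^{-\alpha N}$, every density is bounded by $e^{C_0N}$.

\smallskip\noindent{\bf Step 1: Lowering $H$.} Suppose that $f^0\le e^H$, with $N^{3\delta}\le H\le C_0N$. We claim that $f^T\ge(c_1/4)f'$ for a density $f'\le\exp\{HN^{-\delta}\}$.

Take case (i) with $R=\lceil N^{1+2\delta}/H\rceil$. Then $R=o(N)$ and $NRH/T\le CN^{-10\delta}$. By Lemma \ref{coarse}(b), the time average of $u^0$ is at least $c_1$. As $u^0\le1$, we have $u^0\ge c_1/2$ during a fraction at least $c_1/2$ of $[0,T]$. By Lemma \ref{ent} and \eqref{defect}, there is a time $t\le T$ at which
\[
u^0\ge c_1/2\;,\qquad E_\nu[u\log(1+u)]\le\Ent(1+u)+2\le CHN^{-2\delta}\log N\;.
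\]
By Markov's inequality, the set $B=\{\log(1+u)\le HN^{-\delta}/2\}$ satisfies $E_\nu[u;B]\ge c_1/4$ for large $N$. Consider the function
\[
f^t(\eta)\sum_x\omega(\eta_x)\,\mb 1\{(\eta_{x+1},\dots,\eta_{x+L-1})\in B\}\;.
\]
It is translation invariant, it is at most $f^t$, and its $\mu$-mean is $E_\nu[u;B]$. By \eqref{u}, \eqref{Z} and $M\ge c_0N$, we have $f^t\omega(\eta_0)\le Cu$, so that it is bounded by $CL\exp\{HN^{-\delta}/2\}$. Normalize it and let it evolve up to time $T$. Since $HN^{-\delta}\gg\log N$, this proves the claim.

\smallskip\noindent{\bf Step 2: Reaching $\mu$.} Suppose that $f^0\le e^H$ with $H=N^{3\delta}$. We claim that $\|(c_2-f^T)_+\|_{L^1(\mu)}\to0$ for some $c_2>0$.

Take case (ii) with $R=\lceil N(\log N)^{-2/(\alpha-2)}\rceil$. Here $N^2H/T=N^{-9\delta}$. By Lemma \ref{coarse}(a), $\bar E[n_R]\le C$. By Lemma \ref{ent} and \eqref{defect}, the time average of $\Ent(1+u)$ is at most
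\[
C\log N\,\{(\log N)^{-2}+N^{-3\delta/2}\}\to0\;.
\]
For $n>2c_1N$ we have $\omega(n)\ge(2c_1)^{\alpha-1}n/N$. By Lemma \ref{coarse}(b), applied with $c_1N$ in place of $R$, the time average of $u^0$ is bounded below. Hence there are $c_2>0$ and times $t\le T$ at which $u^0\ge2c_2$ and $\Ent(1+u)\to0$. By Pinsker's inequality, $E_\nu|u-u^0|\to0$.

On $\ms E^0$, $L\nu(\eta_0)/Z\to1$ uniformly. Thus, on this set, $f^t\ge u/2$ by \eqref{u}, and $\mu(\eta)\le2L^{-1}\nu(\eta_1,\dots,\eta_{L-1})$. By translation invariance,
\[
\|(c_2-f^t)_+\|_{L^1(\mu)}\le c_2\,\mu(\Delta)+E_\nu[(2c_2-u)_+]\to0\;.
\]
The left hand side does not increase with $t$, which proves the claim.

\smallskip\noindent{\bf Step 3: Iteration.} After at most $k=\lceil1/\delta\rceil$ applications of Step 1 we may apply Step 2. Hence there is $c_3>0$ such that, for large $N$, any two translation invariant probability measures are at distance at most $1-c_3$ after time $(k+1)T$. The positive and negative parts of a translation invariant signed measure are translation invariant. The distance between $m\mc P_t$ and $\mu$ is therefore contracted by the factor $1-c_3$ in each time interval of length $(k+1)T$. It is $o(1)$ at time $N^{2+2\epsilon}$, and $\epsilon$ is arbitrary.
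\end{proof}

\section{Proof of Theorem \ref{mt3}}

Here $Q=L-1$ and $\theta\ge cN^\alpha\gg t_N$. Say that a transition starts when the process jumps from a configuration of a well and then reaches another well before this one. By Theorem \ref{mt1}, under $\mb P_\mu$ transitions start at mean rate
\begin{equation}\label{rate}
\sum_x\Cap_N(\ms E^x,\ms E\setminus\ms E^x)=\frac{1+o(1)}\theta\;.
\end{equation}

\smallskip\noindent{\bf The stationary process.} Let $\bb P$ be the law of the limit process started from the uniform measure. Apply Theorem \ref{mt2} and the Markov property to functions $x\mapsto\phi(x/L)$ with $\phi$ continuous. We find that under $\mb P_\mu$, at any fixed times $\theta s_1,\dots,\theta s_k$, the process is in $\ms E$ with probability $1-o(1)$, and the rescaled positions of the condensate converge in law to the corresponding marginal of $\bb P$.

Fix $T>0$ and divide $[0,\theta T]$ into intervals of length $\theta\delta$, where $\delta<1/2$ and $T/\delta$ is an integer. Let $\mc N$ be the number of transitions which start in $[0,\theta T]$. On the event that the process is in $\ms E$ at all the endpoints, let $\mc N'$ be the number of intervals whose endpoints give positions at distance larger than $\delta L$. Set $\mc N'=0$ outside this event. Then $\mc N'\le\mc N$ and, by \eqref{rate},
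\[
\limsup_{N\to\infty}\mb P_\mu[\mc N\ne\mc N']\le T-\frac T\delta(1-e^{-\delta})(1-2\delta)\le3T\delta\;.
\]
If $\mc N=\mc N'$ and the process is in $\ms E$ at all the endpoints, each interval contains at most one transition. The positions at the endpoints then determine the sequence of wells visited, and the rescaled times of the transitions up to an error $\delta$. The mean time spent in $\Delta$ is $\theta T\mu(\Delta)=o(\theta)$. Let $N\to\infty$ and then $\delta\to0$. The number of jumps of $X^{N,0}$ in a bounded interval, their times and the successive positions converge jointly to those under $\bb P$. This implies convergence in the Skorohod topology.

By translation invariance, the law of $X^{N,0}-X^{N,0}_0$ is the same under every $\mb P_{\mu^x}$ as under $\mb P_{\mu(\cdot|\ms E)}$. Hence the law of $X^{N,0}$ converges to $\bb P_{\mf b}$ whenever the initial law is a mixture $\sum_x\mf b_N(x)\mu^x$ with $\sum_x\mf b_N(x)\delta_{x/L}\to\mf b$.

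\smallskip\noindent{\bf Proof of (M1) and (M3).} Let $s=t_N/2$. A translation invariant event has the same probability under $\mb P_\eta$ as under the average of the translates of $\mb P_\eta$. By Proposition \ref{mix}, uniformly over $\eta$ and over the translation invariant sets $B$ of trajectories,
\begin{equation}\label{inv}
\mb P_\eta[\eta(s+\cdot)\in B]=\mb P_\mu[B]+o(1)\;.
\end{equation}
This proves ({\bf M3}).

Let $\Pi_x$ be the map which translates a configuration of $\ms E$ so as to bring its condensate to $x$, and which is constant on $\Delta$. It is translation invariant. By \eqref{inv}, the law of $\Pi_x\eta(s)$ is within $o(1)$ of $\mu^x$, whatever the initial configuration. As $\Pi_x$ is the identity on $\ms E^x$,
\[
\|\mb P_\zeta[\eta(s)\in\cdot\,]-\mu^x\|_{\rm TV}\le\mb P_\zeta[\eta(s)\notin\ms E^x]+o(1)\;,\qquad\zeta\in\ms E^x\;.
\]
By \eqref{inv} and \eqref{rate}, $\eta(s)$ and $\eta(2s)$ lie in the same well with probability $1-o(1)$, uniformly in $\eta(0)$. The Markov property at time $s$ shows that the law of $\eta(t_N)$ is within $o(1)$ of a mixture of the measures $\mu^x$. The weights of this mixture are necessarily within $o(1)$ of $\mf b_\eta$ in total variation. This proves ({\bf M1}).

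\smallskip\noindent{\bf Proof of (M2).} The first assertion follows from ({\bf M1}) and from the convergence for mixtures obtained above. For $\zeta\in\ms E^x$, let $\varepsilon(\zeta)$ be the $\mb P_\zeta$-probability that $\eta(t_N)\notin\ms E^x$ or that another well is visited before time $t_N$. Its $\mu^x$-average $\varepsilon_N$ does not depend on $x$, and tends to $0$ by \eqref{rate} and since $\mu(\Delta)\to0$. Set
\[
\ms G^x=\{\zeta\in\ms E^x:\varepsilon(\zeta)\le\sqrt{\varepsilon_N}\}\;,
\]
so that $\mu^x(\ms G^x)\ge1-\sqrt{\varepsilon_N}$. If $\xi_N\in\ms G^{x_N}$, then $\mf b_{\xi_N}(x_N)\to1$. Moreover, with probability $1-o(1)$, $X^{N,0}$ stays at $x_N/L$ for a time at most $t_N/\theta\to0$ and then follows $X^{N,t_N}$, which starts from the same point. The second assertion thus follows from the first. \qed

\end{document}
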